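\documentclass[a4paper,10pt]{amsart}
\usepackage{a4wide,amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}_L}
\newcommand{\K}{\mathcal{K}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\e}{\varepsilon}
\newcommand{\pa}{\partial}
\renewcommand{\rho}{\varrho}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\supp}{supp}

\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\title[Endpoint multilinear restriction for paraboloids]{The endpoint multilinear restriction estimate for paraboloids via the Wasserstein distance}
\author{Claude}
\date{Autonomous unpublished manuscript}

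\begin{document}

\begin{abstract}
We prove the endpoint case of the multilinear restriction conjecture of Bennett, Carbery and Tao for the paraboloid in every dimension. The result extends to graphs of quadratic polynomials with a common quadratic part of any signature. We treat the waves as a single quantum fluid and differentiate twice in time the 2-Wasserstein distance from its density to the uniform density on a large torus. The Bohm stress is indefinite, but its contribution to this derivative has a sign. The same computation gives a global space-time bound for defocusing nonlinear Schr\"odinger equations.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

This paper concerns the product of $n+1$ dispersive waves on $\R^{1+n}$ that travel in independent directions. Fix a real symmetric $n\times n$ matrix $Q$ and vectors $b_0,\dots,b_n\in\R^n$. With $D=-i\nabla$, we study
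\begin{equation}\label{eq:wave}
 i\pa_t u_j=h_j(D)u_j,\qquad h_j(\xi)=\tfrac12\,\xi\cdot Q\xi+b_j\cdot\xi,\qquad j=0,\dots,n,
\end{equation}
with data $u_j|_{t=0}=f_j\in L^2(\R^n)$. The solution
\[
 u_j(t,x)=(2\pi)^{-n/2}\int_{\R^n}e^{i(x\cdot\xi-th_j(\xi))}\hat f_j(\xi)\,d\xi
\]
is the Fourier extension of $\hat f_j$ from the graph of $-h_j$. For $Q=I$ and $b_j=0$, this graph is the paraboloid and \eqref{eq:wave} is the free Schr\"odinger equation. The waves are \emph{transversal} if the velocities $\nabla h_j(\xi_j)$, $\xi_j\in\supp\hat f_j$, are bounded and span simplices of volume bounded below. The inequality in question is
\begin{equation}\label{eq:endpoint}
 \Big\|\prod_{j=0}^n u_j\Big\|_{L^{2/n}(\R^{1+n})}\le C\prod_{j=0}^n\|f_j\|_{L^2(\R^n)}.
\end{equation}

Bennett, Carbery and Tao \cite{BCT} conjectured \eqref{eq:endpoint} for arbitrary transversal smooth hypersurfaces, and proved it on balls of radius $R$ with a loss $R^\e$. Their theorem underlies the Bourgain--Guth method \cite{BG} and the decoupling theorem \cite{BD}. Guth \cite{Guth} removed the loss from the companion Kakeya inequality. This reduces the loss in \eqref{eq:endpoint} to a power of $\log R$, see \cite{Ben,Zhang}. Tao \cite{Tao} obtained a loss-free bound in $L^p$ for every $p>2/n$, with a constant that blows up as $p\downarrow2/n$. For the paraboloid with $n=2$, Ramos \cite{Ramos} found the sharp dependence on transversality, again with a loss $R^\e$. A route to the endpoint through the Mizohata--Takeuchi conjecture was identified in \cite{CHV}, but Cairo \cite{Cairo} disproved that conjecture. For $n=1$, \eqref{eq:endpoint} follows from Plancherel's theorem. For $n\ge2$ we know of no earlier proof, even for the paraboloid.

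Our method comes from fluid dynamics. Carrillo, Choi and Tse \cite{CCT} bounded the second time derivative of the squared Wasserstein distance $W_2^2$ along solutions of Euler type systems. They used the first derivative as a corrector in a Lyapunov functional, to prove convergence to equilibrium under damping. Lu \cite{Lu} recently used such a corrector for Langevin dynamics. In a different direction, Serre \cite{Serre} combined optimal transport in space-time with the arithmetic--geometric mean inequality to bound the determinant of a divergence-free positive semidefinite tensor. The Schr\"odinger equation is also an Euler system, through the Madelung transform (see \cite{vR} for the Wasserstein point of view). Its stress, however, contains the Bohm term $-\frac14\rho\nabla^2\log\rho$. This term is indefinite, and Serre lists the Schr\"odinger equation among the models to which his theory does not apply.

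We use the second derivative of \cite{CCT} to (a) prove \eqref{eq:endpoint} for the system \eqref{eq:wave} in every dimension, and (b) derive a new space-time estimate for defocusing nonlinear Schr\"odinger equations.

A finite system shows the mechanism. Take free particles $x_i(t)=x_i+tv_i$ and fixed targets $y_i$, $1\le i\le N$. The function
\[
 t\longmapsto\min_{\sigma\in S_N}\sum_i|x_i(t)-y_{\sigma(i)}|^2-\sum_i|x_i(t)|^2
\]
is a minimum of affine functions, so it is concave. It has a corner whenever the particles exchange targets. Its slope is bounded by $2\max_i|y_i|\sum_i|v_i|$, so the total strength of these exchanges is bounded over all time. Exchanges are forced when streams with different velocities cross, and \eqref{eq:endpoint} measures such crossings.

For waves we apply this idea to the total density $\rho=\sum_j|u_j|^2$, periodized on a torus, and take its mean value $\bar\rho$ as the target. The new point is Proposition~\ref{prop:bohm}. If $H$ is the Jacobian matrix of the optimal map from $\rho$ to $\bar\rho$, then
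\[
 -\int\rho\,\big(Q\,\nabla^2\log\rho\;Q\big):H\,dx\ge0\qquad\text{for every symmetric matrix }Q.
\]
This leads to the inequality (Corollary~\ref{cor:second})
\[
 \frac12\frac{d^2}{dt^2}W_2^2(\rho_t,\bar\rho)\le\int\tr A\,dx-n\bar\rho^{-1/n}\int(\det G)^{1/n}dx,
\]
where $G$ is the Gram matrix of the waves and their velocity derivatives, and $\tr A$ is twice the kinetic energy density. Integrating in time and letting the torus grow gives Theorem~\ref{thm:det}. For $n+1$ waves, $\det G$ is the squared modulus of their Wronskian. Transversality allows us to divide by the symbol of the Wronskian, and \eqref{eq:endpoint} follows (Theorem~\ref{thm:main} and Corollary~\ref{cor:paraboloid}). The constant does not depend on $Q$.

Section~\ref{sec:nls} treats the nonlinear equation, and Section~\ref{sec:examples} gives examples. We do not prove the conjecture of \cite{BCT} for general hypersurfaces. In particular, the sphere and the cone are not covered.

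\section{Preliminary results}\label{sec:prelim}

We first recall what we need from optimal transport, and then put \eqref{eq:wave} in hydrodynamic form. Throughout, $\T=\R^n/L\Z^n$ and $X:Y=\sum_{k,l}X_{kl}Y_{kl}$.

\begin{definition}
For nonnegative densities $\rho,\omega$ of equal mass on $\T$, we set
\[
 W_2^2(\rho,\omega)=\inf_\pi\iint\operatorname{dist}(x,y)^2\,d\pi(x,y),
\]
where $\pi$ ranges over the nonnegative measures with marginals $\rho$ and $\omega$. The mean value of $\rho$ is denoted by $\bar\rho$.
\end{definition}

\subsection{Existence of smooth transport maps}

The following result is found in \cite{CE}; for the solvability of the equation see also \cite{Li}.

\begin{proposition}\label{prop:map}
Let $\rho\in C^\infty(\T)$ be positive. There is a unique $\psi\in C^2(\T)$ of mean zero such that
\begin{equation}\label{eq:MA}
 H:=I+\nabla^2\psi>0,\qquad\det H=\rho/\bar\rho.
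\end{equation}
The function $\psi$ is smooth, $x\mapsto x+\nabla\psi(x)$ is the optimal map from $\rho$ to $\bar\rho$, and $W_2^2(\rho,\bar\rho)=\int_{\T}|\nabla\psi|^2\rho\,dx$.
\end{proposition}

The cofactor matrix of a Hessian is divergence-free. Hence
\begin{equation}\label{eq:piola}
 \nabla\cdot(\rho H^{-1})=\bar\rho\,\nabla\cdot\cof H=0.
\end{equation}

\begin{proposition}\label{prop:smooth}
The function $\psi$ satisfies $|\nabla\psi|\le\sqrt n\,L/2$. If $\rho\in C^\infty(\R\times\T)$ is positive and $\bar\rho$ is constant in time, then $\psi$ is smooth in $(t,x)$ and
\begin{equation}\label{eq:linMA}
 \pa_t\rho=\nabla\cdot\big(\rho H^{-1}\nabla\pa_t\psi\big).
\end{equation}
\end{proposition}

\begin{proof}
On a line parallel to the $k$th axis, $g=\pa_k\psi$ is $L$-periodic, has mean zero and satisfies $g'>-1$. Thus $g(s+r)\ge g(s)-r$ and $g(s-r)\le g(s)+r$ for $r\ge0$. Averaging over $r\in[0,L]$ gives $|g(s)|\le L/2$.

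For $k\ge0$ and $0<\alpha<1$, the map $\psi\mapsto\det(I+\nabla^2\psi)-1$ is smooth between the mean-zero subspaces of $C^{k+2,\alpha}(\T)$ and $C^{k,\alpha}(\T)$. Its derivative at a solution of \eqref{eq:MA} is $\chi\mapsto\nabla\cdot(\cof H\,\nabla\chi)$, which is an isomorphism by Schauder theory. The implicit function theorem and uniqueness show that $t\mapsto\psi_t$ is smooth with values in each $C^{k+2,\alpha}$. Differentiating \eqref{eq:MA} in time and using \eqref{eq:piola} gives \eqref{eq:linMA}.
\end{proof}

\subsection{Hydrodynamic form of the equation}

We use a formulation that is linear in the unknown, so that solutions can be added and averaged.

\begin{definition}\label{def:flow}
Let $X=\R^n$ or $X=\T$. A \emph{$Q$-flow} on $X$ is a function $G\in L^\infty(\R;L^1(X))$ with values in the positive semidefinite Hermitian matrices of size $n+1$, written as
\[
 G=\begin{pmatrix}\rho&z^*\\ z&A\end{pmatrix},\qquad z\in\mathbb C^n,\qquad m:=\Re z,
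\]
which satisfies, in the sense of distributions,
\begin{equation}\label{eq:flow}
 \Im z=-\tfrac12Q\nabla\rho,\qquad\pa_t\rho+\nabla\cdot m=0,\qquad
 \pa_tm+\nabla\cdot\big(\Re A-\tfrac14Q\,\nabla^2\rho\,Q\big)=0.
\end{equation}
\end{definition}

\begin{proposition}\label{prop:madelung}
Let $h(\xi)=\frac12\xi\cdot Q\xi+b\cdot\xi$ and $V=\nabla h(D)=QD+b$. Suppose that $f$ and $Vf$ belong to $L^2(\R^n)$, and set
\[
 u=e^{-ith(D)}f,\qquad\Psi=(u,V_1u,\dots,V_nu)^\top.
\]
Then $\Psi\Psi^*$ is a $Q$-flow on $\R^n$, with $\|\rho_t\|_{L^1}=\|f\|_{L^2}^2$ and $\|m_t\|_{L^1}\le\|f\|_{L^2}\|Vf\|_{L^2}$.
\end{proposition}

\begin{proof}
The group $e^{-ith(D)}$ is unitary and commutes with $V$. This gives the bounds, and it allows us to assume by density that $\hat f\in C_c^\infty$. The first equation in \eqref{eq:flow} follows from $z=\bar u\,(-iQ\nabla u+bu)$.

Each remaining quantity is an integral of
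\[
 (2\pi)^{-n}e^{i(x\cdot(\xi-\eta)-t(h(\xi)-h(\eta)))}\hat f(\xi)\overline{\hat f(\eta)}
\]
against a symbol. Put $a=\frac12(\nabla h(\xi)+\nabla h(\eta))$ and $d=\frac12Q(\xi-\eta)$, so that $\nabla h(\xi)=a+d$ and $\nabla h(\eta)=a-d$. The symbols of $\rho$, $m$, $\Re A$ and $-\frac14Q\nabla^2\rho\,Q$ are, respectively,
\[
 1,\qquad a,\qquad a\otimes a-d\otimes d,\qquad d\otimes d.
\]
Since $h$ is quadratic, $h(\xi)-h(\eta)=a\cdot(\xi-\eta)$. Both conservation laws follow.
\end{proof}

Let $G$ be a smooth $Q$-flow with $\rho>0$. Set $v=m/\rho$ and $S=A-zz^*/\rho$. As a Schur complement, $S$ is Hermitian and satisfies
\begin{equation}\label{eq:schur}
 S\ge0,\qquad\det G=\rho\det S.
\end{equation}
We have $\Re(zz^*)=m\otimes m+\frac14Q\nabla\rho\otimes Q\nabla\rho$, so the momentum flux in \eqref{eq:flow} equals $\rho v\otimes v+\Pi$, where
\begin{equation}\label{eq:Pi}
 \Pi=\Re S-\tfrac14\,\rho\,Q\,\nabla^2\log\rho\;Q.
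\end{equation}

\section{Temporal derivatives of the Wasserstein distance along quantum flows}\label{sec:derivatives}

\subsubsection*{The idea}
In the second derivative of $W_2^2$, a stress $\Pi$ is tested against the positive matrix $H$. A classical pressure gives a positive contribution at every point. The Bohm term in \eqref{eq:Pi} does not. But $\log\rho$ equals $\log\det H$ up to a constant, so the Bohm term is itself a function of the transport map. One integration by parts then turns its contribution into a sum of squares.

We begin with a periodic version of \cite[Theorem~1]{CCT}. The smoothness of the transport map allows us to state it as an identity.

\begin{theorem}\label{thm:second}
Let $\rho>0$, $v$ and a symmetric matrix field $\Pi$ be smooth on $\R\times\T$, and suppose that
\[
 \pa_t\rho+\nabla\cdot(\rho v)=0,\qquad\pa_t(\rho v)+\nabla\cdot(\rho v\otimes v+\Pi)=0.
\]
Let $\psi$ and $H$ be given by \eqref{eq:MA}, and set $w=v+H^{-1}\nabla\pa_t\psi$. Then
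\begin{equation}\label{eq:K}
 \K(t):=\frac12\frac{d}{dt}W_2^2(\rho_t,\bar\rho)=-\int_{\T}\rho v\cdot\nabla\psi\,dx,
\end{equation}
and
\begin{equation}\label{eq:Kprime}
 \K'(t)=\int_{\T}\tr(\rho v\otimes v+\Pi)\,dx-\int_{\T}\Pi:H\,dx-\int_{\T}\rho\,w\cdot Hw\,dx.
\end{equation}
\end{theorem}

\begin{proof}
By \eqref{eq:linMA} and the continuity equation, $\nabla\cdot(\rho w)=0$. Thus $\rho w$ is orthogonal to all periodic gradients. Differentiating $\frac12\int|\nabla\psi|^2\rho\,dx$, we find
\[
 \K=\int_{\T}\rho\,\nabla\psi\cdot\big(\nabla^2\psi\,v+\nabla\pa_t\psi\big)\,dx=\int_{\T}\rho\,\nabla\psi\cdot(Hw-v)\,dx.
\]
Since $H\nabla\psi=\nabla(\psi+\frac12|\nabla\psi|^2)$, the term containing $w$ vanishes. This proves \eqref{eq:K}.

Differentiating once more and using the momentum equation gives
\[
 \K'=-\int_{\T}(\rho v\otimes v+\Pi):(H-I)\,dx-\int_{\T}\rho v\cdot\nabla\pa_t\psi\,dx.
\]
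Finally, since $v=w-H^{-1}\nabla\pa_t\psi$ and $\int\rho w\cdot\nabla\pa_t\psi\,dx=0$,
\[
 \int_{\T}\rho\,v\cdot(Hv+\nabla\pa_t\psi)\,dx=\int_{\T}\rho\,v\cdot Hw\,dx=\int_{\T}\rho\,w\cdot Hw\,dx.
\]
This proves \eqref{eq:Kprime}.
\end{proof}

The next proposition is the main step. Differentiating the Monge--Amp\`ere equation twice is the device behind Caffarelli's contraction theorem \cite{Caf}, and Kolesnikov \cite{Kol} used it in integrated form. Here we contract the resulting identity with $QHQ$.

\begin{proposition}\label{prop:bohm}
Let $\rho\in C^\infty(\T)$ be positive and let $H$ be given by \eqref{eq:MA}. For every real symmetric matrix $Q$,
\[
 -\int_{\T}\rho\,\big(Q\,\nabla^2\log\rho\;Q\big):H\,dx\ge0.
\]
\end{proposition}

\begin{proof}
{\em Step 1:} We sum over repeated indices. Write $H^{ab}$ for the entries of $H^{-1}$, denote derivatives of $\psi$ by subscripts, and put $B=QHQ$. Then
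\[
 \big(Q\,\nabla^2\log\rho\;Q\big):H=B_{kl}\,\pa_k\pa_l\log\rho.
\]
Differentiating $\log\rho=\log\det H+\log\bar\rho$ twice gives
\[
 \pa_k\pa_l\log\rho=H^{ab}\psi_{abkl}-H^{aa'}H^{bb'}\psi_{abk}\psi_{a'b'l}.
\]
By \eqref{eq:piola} and $\pa_aB_{kl}=Q_{kk'}\psi_{ak'l'}Q_{l'l}$, an integration by parts in $x_a$ yields
\[
 \int_{\T}\rho H^{ab}\psi_{abkl}B_{kl}\,dx=-\int_{\T}\rho H^{ab}Q_{kk'}Q_{ll'}\psi_{bkl}\psi_{ak'l'}\,dx.
\]
The quantity in the statement therefore equals $\int_{\T}\rho\,\Gamma\,dx$, where
\[
 \Gamma=\Big(H^{aa'}Q_{bb'}Q_{cc'}+H^{aa'}H^{bb'}B_{cc'}\Big)\psi_{abc}\psi_{a'b'c'}.
\]

{\em Step 2:} We show that $\Gamma\ge0$ at each point. Let $o_1,\dots,o_n$ be an orthonormal eigenbasis of $H^{1/2}QH^{1/2}$, with real eigenvalues $q_1,\dots,q_n$. Put $e_a=H^{-1/2}o_a$. Then
\[
 H^{-1}=\sum_ae_a\otimes e_a,\qquad Q=\sum_aq_a\,e_a\otimes e_a,\qquad B=\sum_aq_a^2\,e_a\otimes e_a.
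\]
The numbers $\tau_{abc}=\nabla^3\psi(e_a,e_b,e_c)$ are symmetric in $a,b,c$. Hence
\[
 \Gamma=\sum_{a,b,c}(q_bq_c+q_c^2)\,\tau_{abc}^2=\frac12\sum_{a,b,c}(q_b+q_c)^2\,\tau_{abc}^2\ge0.\qedhere
\]
\end{proof}

\begin{corollary}\label{cor:second}
Let $G$ be a smooth $Q$-flow on $\T$ with $\rho>0$. Then $|\K(t)|\le\frac12\sqrt n\,L\,\|m_t\|_{L^1(\T)}$ and
\[
 \K'(t)\le\int_{\T}\tr A\,dx-n\,\bar\rho^{-1/n}\int_{\T}(\det G)^{1/n}\,dx.
\]
\end{corollary}

\begin{proof}
The first bound follows from \eqref{eq:K} and Proposition~\ref{prop:smooth}. For the second, we apply Theorem~\ref{thm:second} with $\Pi$ given by \eqref{eq:Pi}. The first integral in \eqref{eq:Kprime} equals $\int\tr A\,dx$, because $Q\nabla^2\rho\,Q$ has mean zero. The last integral is nonnegative. By Proposition~\ref{prop:bohm},
\[
 \int_{\T}\Pi:H\,dx\ge\int_{\T}\Re S:H\,dx.
\]
The matrix $\Im S$ is antisymmetric, so $\Re S:H=\tr(H^{1/2}SH^{1/2})$. The arithmetic--geometric mean inequality, \eqref{eq:MA} and \eqref{eq:schur} give
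\[
 \Re S:H\ge n(\det S\det H)^{1/n}=n\,\bar\rho^{-1/n}(\det G)^{1/n}.\qedhere
\]
\end{proof}

\section{Multilinear estimates at the endpoint}\label{sec:main}

We now return to $\R^n$. We first prove a determinant bound that needs no assumption on the frequencies, and then specialize to transversal waves.

\subsection{The case without transversality}

\begin{theorem}\label{thm:det}
Let $G$ be a $Q$-flow on $\R^n$. Set $M=\|\rho\|_{L^\infty(\R;L^1)}$ and $J=\|m\|_{L^\infty(\R;L^1)}$. Then
\[
 \iint_{\R\times\R^n}(\det G)^{1/n}\,dx\,dt\le n^{-1/2}M^{1/n}J.
\]
\end{theorem}

\begin{proof}
Put $E=\|\tr A\|_{L^\infty(\R;L^1)}$. For $L>0$, the series
\[
 G^L(t,x)=\sum_{k\in\Z^n}G(t,x+Lk)
\]
converges in $L^1_{\rm loc}(\R^{1+n})$. The equations \eqref{eq:flow} are linear with constant coefficients, so $G^L$ is a $Q$-flow on $\T$. Let $\eta_\e\ge0$ be a standard mollifier on $\R^{1+n}$, and define
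\[
 G^{L,\e}=\eta_\e*G^L+\e\,\operatorname{diag}(1,0,\dots,0).
\]
This is a smooth $Q$-flow on $\T$ with positive density. At every time it satisfies
\[
 \bar\rho\le ML^{-n}+\e,\qquad\int_{\T}|m|\,dx\le J,\qquad\int_{\T}\tr A\,dx\le E.
\]
Integrating the inequality of Corollary~\ref{cor:second} over $(-T,T)$, we obtain
\[
 \int_{-T}^T\int_{\T}(\det G^{L,\e})^{1/n}\,dx\,dt\le\frac1n\,(ML^{-n}+\e)^{1/n}\big(2TE+\sqrt n\,LJ\big).
\]
Along a sequence $\e\to0$ we have $G^{L,\e}\to G^L$ almost everywhere. Moreover $G^L\ge G\ge0$ as Hermitian matrices, so $\det G^L\ge\det G$. Fatou's lemma gives
\[
 \int_{-T}^T\int_{[-L/2,L/2]^n}(\det G)^{1/n}\,dx\,dt\le\frac{M^{1/n}}n\Big(\frac{2TE}L+\sqrt n\,J\Big).
\]
We let $L\to\infty$, and then $T\to\infty$.
\end{proof}

\begin{remark}
For $Q=0$ and real $G$, Theorem~\ref{thm:det} is, up to the constant, Serre's inequality for gases \cite{Serre}. The content of the theorem is that the Bohm stress costs nothing.
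\end{remark}

For solutions $u_0,\dots,u_n$ of \eqref{eq:wave}, let $\Psi_j$ be the vector associated with $u_j$ and $h_j$ in Proposition~\ref{prop:madelung}. Their \emph{Wronskian} is
\[
 \W[f_0,\dots,f_n]=\det(\Psi_0,\dots,\Psi_n).
\]

\begin{corollary}\label{cor:wronskian}
If $f_j$ and $\nabla h_j(D)f_j$ belong to $L^2(\R^n)$ for all $j$, then
\[
 \iint_{\R\times\R^n}\big|\W[f_0,\dots,f_n]\big|^{2/n}dx\,dt\le n^{-1/2}\Big(\sum_j\|f_j\|_{L^2}^2\Big)^{\frac12+\frac1n}\Big(\sum_j\|\nabla h_j(D)f_j\|_{L^2}^2\Big)^{\frac12}.
\]
\end{corollary}

\begin{proof}
All the $h_j$ have the same matrix $Q$, so $G=\sum_j\Psi_j\Psi_j^*$ is a $Q$-flow. It is the product of the square matrix $(\Psi_0,\dots,\Psi_n)$ with its adjoint, and hence $\det G=|\W|^2$. We apply Theorem~\ref{thm:det}, bounding $M$ and $J$ by Proposition~\ref{prop:madelung} and the Cauchy--Schwarz inequality.
\end{proof}

\subsection{The transversal case}

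For $v_0,\dots,v_n\in\R^n$, put
\[
 \Lambda(v_0,\dots,v_n)=\det\begin{pmatrix}1&\cdots&1\\ v_0&\cdots&v_n\end{pmatrix}.
\]
Let $\V_j=\nabla h_j(\supp\hat f_j)$ be the set of velocities of the $j$th wave. We assume that, for some invertible matrix $N$, some $c\in\R^n$ and some $\theta>0$:
\begin{enumerate}
\item[{\bf (H1)}] each $\V_j$ lies in the ellipsoid $\{c+Ny:|y|\le1\}$;
\item[{\bf (H2)}] $|\Lambda|\ge\theta\,|\det N|$ on $\V_0\times\dots\times\V_n$.
\end{enumerate}

\begin{theorem}\label{thm:main}
Let $n\ge1$, let $Q$ be any real symmetric matrix, and let $f_0,\dots,f_n\in L^2(\R^n)$ satisfy {\bf (H1)}--{\bf (H2)}. Then the solutions of \eqref{eq:wave} satisfy
\[
 \Big\|\prod_{j=0}^nu_j\Big\|_{L^{2/n}(\R^{1+n})}\le C(n,\theta)\,|\det N|^{-1/2}\prod_{j=0}^n\|f_j\|_{L^2(\R^n)}.
\]
\end{theorem}

\begin{proof}
{\em Step 1: Reductions.} The functions $\tilde u_j(t,y)=u_j(t,Ny+tc)$ solve \eqref{eq:wave} with symbols
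\[
 \tilde h_j(\zeta)=h_j(N^{-\top}\zeta)-c\cdot N^{-\top}\zeta.
\]
These share the matrix $N^{-1}QN^{-\top}$, and the new velocity sets are $N^{-1}(\V_j-c)$. The change of variables divides $\Lambda$ by $\det N$. It multiplies the norm of the product by $|\det N|^{-n/2}$ and each $\|f_j\|_{L^2}$ by $|\det N|^{-1/2}$. We may thus assume that $N=I$ and $c=0$.

By truncating in frequency and using Fatou's lemma, we may also assume that each $\hat f_j$ has compact support, and hence is integrable. Finally we normalize $\|f_j\|_{L^2}=1$.

{\em Step 2: The Wronskian.} Set $p=2/n$. For any data $g_j$ of unit norm whose velocities lie in the unit ball, Corollary~\ref{cor:wronskian} gives
\begin{equation}\label{eq:Wbound}
 \big\|\W[g_0,\dots,g_n]\big\|_{L^p}\le c_n:=n^{-n/4}(n+1)^{(n+1)/2}.
\end{equation}
If the $\hat g_j$ are integrable, then by multilinearity of the determinant
\begin{equation}\label{eq:Wsymbol}
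 \W[g_0,\dots,g_n]=\int\Lambda\big(\nabla h_0(\xi_0),\dots,\nabla h_n(\xi_n)\big)\prod_{j=0}^n\frac{e^{i(x\cdot\xi_j-th_j(\xi_j))}}{(2\pi)^{n/2}}\,\hat g_j(\xi_j)\,d\xi_0\cdots d\xi_n.
\end{equation}

{\em Step 3: Division by the symbol.} We use the standard Fourier series expansion of a smooth multilinear multiplier. Choose $\chi\in C_c^\infty((-\pi,\pi)^n)$ equal to $1$ on the unit ball. Choose $\beta\in C^\infty(\R)$ with $\beta(\lambda)=1/\lambda$ for $|\lambda|\ge\theta$. The function
\[
 \sigma(v_0,\dots,v_n)=\beta\big(\Lambda(v_0,\dots,v_n)\big)\prod_j\chi(v_j)
\]
depends only on $n$ and $\theta$. It is smooth and compactly supported in $(-\pi,\pi)^{n(n+1)}$, and on this cube
\[
 \sigma=\sum_{k\in(\Z^n)^{n+1}}a_k\prod_je^{ik_j\cdot v_j}
\]
with rapidly decreasing coefficients. In particular $\sum_k|a_k|^s<\infty$ for $s=\min\{p,1\}$.

Put $f_j^k=e^{ik_j\cdot\nabla h_j(D)}f_j$. These functions have the same norms and Fourier supports as the $f_j$. By {\bf (H1)}--{\bf (H2)}, $\sigma\Lambda=1$ on $\V_0\times\dots\times\V_n$. Integrating term by term in \eqref{eq:Wsymbol}, we obtain the pointwise identity
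\[
 \prod_ju_j=\sum_ka_k\,\W[f_0^k,\dots,f_n^k].
\]
Since $\|\cdot\|_{L^p}^s$ is subadditive, \eqref{eq:Wbound} yields
\[
 \Big\|\prod_ju_j\Big\|_{L^p}^s\le c_n^s\sum_k|a_k|^s.\qedhere
\]
\end{proof}

The conjecture of \cite{BCT} for the paraboloid is a special case.

\begin{corollary}\label{cor:paraboloid}
Let $\mathcal Eg(t,x)=\int_{\R^n}e^{i(x\cdot\xi-t|\xi|^2/2)}g(\xi)\,d\xi$. Let $K_0,\dots,K_n\subset\R^n$ be compact sets such that $\Lambda\ne0$ on $K_0\times\dots\times K_n$. There is a constant $C$ such that, for all $g_j\in L^2$ supported in $K_j$,
\[
 \Big\|\prod_{j=0}^n\mathcal Eg_j\Big\|_{L^{2/n}(\R^{1+n})}\le C\prod_{j=0}^n\|g_j\|_{L^2}.
\]
The same holds with $|\xi|^2$ replaced by any nondegenerate real quadratic form.
\end{corollary}

\begin{proof}
Take $b_j=0$, so that $\V_j\subset QK_j$ with $Q$ invertible. Then {\bf (H1)} holds with a large ball, and {\bf (H2)} holds by compactness.
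\end{proof}

\begin{remark}
Some of the $h_j$ may have the matrix $-Q$ in place of $Q$. Indeed, $\bar u_j$ solves the equation with symbol $-h_j(-\xi)$, and it has the same modulus and the same velocities as $u_j$.
\end{remark}

\section{Defocusing nonlinear Schr\"odinger equations}\label{sec:nls}

A defocusing nonlinearity adds a positive pressure to the stress, so Theorem~\ref{thm:det} still applies. Consider
\begin{equation}\label{eq:nls}
 i\pa_tu+\tfrac12\Delta u=|u|^{r-1}u,\qquad u|_{t=0}=f\in H^1(\R^n),
\end{equation}
where $r>1$, and $r<1+\frac4{n-2}$ if $n\ge3$. By \cite[Chapters~4 and 6]{Caz}, there is a unique solution $u\in C(\R;H^1)$. It belongs to $L^2_{\rm loc}(\R;W^{1,r+1})$, and it conserves the $L^2$ norm and the energy
\[
 \mathcal H(u)=\frac12\|\nabla u\|_{L^2}^2+\frac2{r+1}\|u\|_{L^{r+1}}^{r+1}.
\]

\begin{theorem}\label{thm:nls}
The solution of \eqref{eq:nls} satisfies
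\[
 \iint_{\R\times\R^n}|u|^{r+1+\frac2n}\,dx\,dt\le\frac{r+1}{r-1}\,\|f\|_{L^2}^{1+\frac2n}\Big(\frac{2\mathcal H(f)}n\Big)^{1/2}.
\]
\end{theorem}

\begin{proof}
Let $F=|u|^{r-1}u$, and let $u_\e$, $F_\e$ be the spatial mollifications of $u$ and $F$. The matrix built from $u_\e$ as in Proposition~\ref{prop:madelung}, with $Q=I$ and $b=0$, satisfies \eqref{eq:flow} up to source terms in the mass and momentum equations. These are, respectively,
\[
 2\Im(\bar u_\e F_\e)\qquad\text{and}\qquad2\Re(\bar F_\e\nabla u_\e)-\nabla\Re(\bar u_\e F_\e).
\]
We have $F\in L^\infty(\R;L^{(r+1)/r})$ and $u\in L^2_{\rm loc}(\R;W^{1,r+1})$. By H\"older's inequality, the sources converge in distributions to $0$ and $-\nabla P$, where $P=\frac{r-1}{r+1}|u|^{r+1}$. Hence
\[
 G=\Psi\Psi^*+\operatorname{diag}(0,P,\dots,P),\qquad\Psi=(u,Du)^\top,
\]
is an $I$-flow. Its Schur complement is $PI$ wherever $u\ne0$, so $\det G=|u|^2P^n$. We apply Theorem~\ref{thm:det} with $M=\|f\|_{L^2}^2$ and $J\le\|f\|_{L^2}(2\mathcal H(f))^{1/2}$.
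\end{proof}

\begin{remark}
For $n=1$, this bound is known from \cite{CGT,PV}. For $n\ge2$, the interaction Morawetz estimates of those papers control the potential energy density against the nonlocal weight $|x|^{-1}*|u|^2$. Theorem~\ref{thm:nls} has the local weight $|u|^{2/n}$ instead.
\end{remark}

\section{Examples and the scope of the method}\label{sec:examples}

\subsection{One space dimension}
For $n=1$ we have $H=\rho/\bar\rho$, and $\psi'$ is a primitive of $\rho/\bar\rho-1$. Thus $\K$ is a periodic form of the interaction functional of \cite{CGT,PV}. Proposition~\ref{prop:bohm} reduces to
\[
 -\int\rho^2(\log\rho)''\,dx=2\int(\rho')^2\,dx.
\]
For $Q=1$ and $b_j=0$, Plancherel's theorem gives
\[
 \iint|\W|^2\,dx\,dt=\iint_{\xi<\eta}(\eta-\xi)\,\big|\hat f_0(\xi)\hat f_1(\eta)-\hat f_0(\eta)\hat f_1(\xi)\big|^2\,d\xi\,d\eta.
\]
If $f_0$ and $f_1$ have unit norm and their frequencies concentrate at $-1$ and $1$, this tends to $2$. The bound of Corollary~\ref{cor:wronskian} tends to $4$.

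\subsection{Flat surfaces}
For $Q=0$ we have $u_j(t,x)=f_j(x-tb_j)$ and $\W=\Lambda(b_0,\dots,b_n)\prod_ju_j$. Theorem~\ref{thm:main} then becomes the Loomis--Whitney inequality, with a constant that is not optimal.

\subsection{Optimality of the exponent}
Take $Q=I$ and $b_j=0$, and let $\xi_0,\dots,\xi_n$ be affinely independent. Set $\hat f_j(\xi)=\lambda^{n/2}\chi(\lambda(\xi-\xi_j))$, where $\chi\ge0$ is a bump function and $\lambda$ is large. Then $\|f_j\|_{L^2}$ does not depend on $\lambda$, and $|u_j|\ge c\lambda^{-n/2}$ for $|t|+|x|\le c\lambda$. Therefore
\[
 \Big\|\prod_ju_j\Big\|_{L^p}\ge c'\lambda^{(n+1)(\frac1p-\frac n2)}.
\]
So no exponent $p<2/n$ is possible in Corollary~\ref{cor:paraboloid}, as is well known. All $p\ge2/n$ follow from the endpoint and the trivial $L^\infty$ bound.

\subsection{Other hypersurfaces}
Proposition~\ref{prop:bohm} requires the density in the Bohm stress to be the one in the Monge--Amp\`ere equation. For a sum of waves, we obtained this from the fact that all the symbols have the same constant Hessian, up to sign. If the Hessians differ, or vary with the frequency, the argument does not apply. The endpoint for such hypersurfaces is left open here.

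\end{document}
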